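\documentclass[11pt]{article}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An Area Law up to Logarithms for the Heisenberg\\
Antiferromagnet via Stable Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The ground state of the XXZ antiferromagnet with anisotropy $\vartheta$ on a
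bipartite graph is, up to local rotations, the top eigenvector of a
token-graph matrix $A_k+\vartheta D_k$.  For $0<\vartheta\leq1$, any spin, and
an even torus of any dimension, we prove that every set $R$ of sites has
entanglement entropy at most $C|\partial R|\log^3(2|R|)$.  The constant does
not depend on the size of the torus, and no spectral gap is assumed.  At
$\vartheta=1$, this is the area law for the Heisenberg antiferromagnet, up to
the logarithmic factor.  The entropy bound follows from a rank theorem: the
ground state is within distance $\eta$ of a vector of Schmidt rank
$\exp(O(|\partial R|\log^3(2|R|/\eta)))$.  We regard the heat flow as a
two-party protocol whose gates have real stable symbols.  Negative correlation
bounds the entanglement created by such a protocol in terms of the charge that
leaks in when its channel is slightly noisy.  A complex rotation and Gaussian
domination then bound the leakage.  The result also gives matrix product
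approximations of subexponential size and passes to infinite volume.
\end{abstract}

\section{Introduction}

The $k$-token graph $F_k(G)$ of a finite graph $G$ has the $k$-subsets of
$V(G)$ as its vertices.  Two subsets are adjacent when they differ by moving
one token along an edge \cite{FM}.  If $A_k$ and $D_k$ denote its adjacency and
degree matrices, then the matrices
\[
 H_k^{(\vartheta)}=A_k+\vartheta D_k
\]
are the fixed-magnetization blocks of an XXZ spin Hamiltonian.  For bipartite
$G$, the value $\vartheta=1$ gives the Heisenberg antiferromagnet, which is
known in complexity theory as bipartite Quantum Max-Cut.

Apte, Parekh, and Sud proposed token graphs as a way to understand such
Hamiltonians \cite{APS}.  Jiang settled two of their conjectures by proving
that the top eigenvalue is concave in $k$ for $-1\leq\vartheta\leq1$.  He also
showed that the top eigenvector has a Lorentzian generating polynomial
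\cite{Jiang}.  At $\vartheta=1$ the top eigenvalue can now be approximated in
polynomial time, by quantum algorithms \cite{RT,BGLW} and by a classical
randomized algorithm \cite{CL}.  These results do not say how entangled the
eigenvector is.  On a lattice, the expected answer is the \emph{area law}: the
entropy of a region scales with its boundary and not with its volume
\cite{ECP}.  This expectation underlies tensor-network computations, for which
the Heisenberg antiferromagnet is a standard test case.  The general theorems
of this kind assume a spectral gap, so they do not cover that model.

We prove the area law, up to a polylogarithmic factor, in every dimension.  Let
$\Lambda=(\Z/\ell\Z)^d$ with $\ell\geq4$ even, place a spin $q/2$ at each site,
and set
\begin{equation}\label{eq:xxz}
 \mathcal H=\sum_{xy}\bigl(S^1_xS^1_y+S^2_xS^2_y+\vartheta S^3_xS^3_y\bigr),
\end{equation}
where the sum runs over nearest-neighbor bonds.  For $0<\vartheta\leq1$ the
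ground state is unique.  Given $R\subseteq\Lambda$, let $\Ent(R)$ be the von
Neumann entropy of its restriction to $R$.  Let $\partial R$ be the set of
bonds with exactly one endpoint in $R$.

\begin{theorem}[Area law]\label{thm:area}
Let $d,q\geq1$ and $0<\vartheta\leq1$.  There is a constant
$C=C(d,q,\vartheta)$ such that, for every even $\ell\geq4$ and every nonempty
$R\subsetneq\Lambda$,
\begin{equation}\label{eq:area}
 \Ent(R)\leq C\,|\partial R|\,\log^3(2|R|).
\end{equation}
\end{theorem}

The set $R$ may have any shape, and the bound is uniform in $\ell$.  The choice
$\vartheta=1$, $d=2$, $q=1$ is the spin-$\frac12$ Heisenberg antiferromagnet on
the square lattice.

We deduce Theorem~\ref{thm:area} from a low-rank approximation that holds at
every accuracy.

\begin{theorem}[Schmidt-rank approximation]\label{thm:rank}
In the setting of Theorem~\ref{thm:area}, let $0<\eta\leq1/2$.  The normalized
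ground state is within Euclidean distance $\eta$ of a vector whose Schmidt rank
across $(R,\Lambda\setminus R)$ is at most
\begin{equation}\label{eq:rank}
 \exp\bigl(C\,|\partial R|\,\log(2|R|)\,\log^2(2|R|/\eta)\bigr).
\end{equation}
\end{theorem}

We do not obtain a strict area law, and we do not expect the exponent three to
be optimal.  For the spin-$\frac12$ chain, conformal field theory predicts one
logarithm \cite{CC}.  For squares in the plane, spin-wave theory and numerical
work predict a leading term proportional to the perimeter \cite{SLRL,KHMS}.

The proof has three parts.  First, each edge heat gate has a real stable
symbol, and this property survives the contraction of networks of gates.
Second, we consider two parties who apply such gates and pass qubits back and
forth.  Suppose that each transmitted qubit is flipped with a small amplitude,
so that the total particle number begins to fluctuate.
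Theorem~\ref{thm:leak} bounds the entanglement of the noiseless output by the
exponential moments of this fluctuation.  Its proof shows that, after a slight
smoothing, the states that one party can hold for different transcripts have
large pairwise overlaps.  Third, we run the heat flow on the ground state as
such a protocol.  The boundary between the parties sweeps out a surface in
space and imaginary time.  A complex rotation bounds the fluctuation by a
Dirichlet energy attached to that surface, and each dyadic length scale
contributes $O(|\partial R|)$ to the energy.

We now compare with earlier work on entanglement.  Area laws have been proved
for gapped chains \cite{Hastings} and for locally gapped frustration-free
systems in the plane \cite{AAG}.  A gap hypothesis is false in our setting.
For example, the Heisenberg ground state has N\'eel order when $d\geq3$, or
when $d=2$ and $q\geq2$ (see \cite{DLS,KLS}), and this order forces the gap to
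close as $\ell\to\infty$ \cite{KT94}.  Without a gap, there are bounds for free
bosons and free fermions \cite{PEDC,Wolf} and for droplet states of the
ferromagnetic XXZ chain \cite{BW}.  There are also conditional bounds, which
assume control of the low-energy density of states or of the specific heat
\cite{Masanes,BC}.  Thermal area laws have constants that grow as a power of
the inverse temperature \cite{WVHC,KAA}, so they do not pass to the ground
state.  We know of no earlier unconditional bound of the form
$|\partial R|\operatorname{polylog}|R|$ for the model \eqref{eq:xxz} in
dimension $d\geq2$.

Several ingredients are borrowed.  Zero-freeness of networks of Heisenberg
gates goes back to Asano and to Suzuki and Fisher \cite{Asano,SF}, and was
recently developed in \cite{WBGL}.  Stability of the heat flow at
$\vartheta=-1$ is due to Borcea, Br\"and\'en, and Liggett \cite{BBL}.  We use
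the symbol computation of \cite{Jiang}.  Gaussian domination is due to Dyson,
Lieb, and Simon \cite{DLS}, and we follow the ground-state argument of Kennedy,
Lieb, and Shastry \cite{KLS}.  Complex rotations were introduced by McBryan and
Spencer \cite{MS} and adapted to quantum systems by Koma and Tasaki
\cite{KT92}.  Communication protocols were used to study ground-state
entanglement in \cite{AHS}.  For free fermions, Klich and Levitov expressed
entanglement through charge fluctuations \cite{KL}.  The main new step here is
Theorem~\ref{thm:leak}, which makes a connection of this kind for interacting
systems.

\section{Token matrices, spins, and stable preliminaries}

Let $G=(V,E)$ be a finite graph.  We identify $a\subseteq V$ with a basis
vector $|a\rangle$ of $(\R^2)^{\otimes V}$ and call $|a|$ its particle number.
For $e\in E$, define
\begin{equation}\label{eq:generator}
 L_e|a\rangle=
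 \begin{cases}
  \vartheta|a\rangle+|a\mathbin\triangle e\rangle,&|a\cap e|=1,\\
  0,&\text{otherwise},
 \end{cases}
 \qquad\qquad H=\sum_{e\in E}L_e .
\end{equation}
The block of $H$ with particle number $k$ is $H^{(\vartheta)}_k$.

To represent \eqref{eq:xxz}, replace each site of $\Lambda$ by $q$ vertices and
each bond by a complete bipartite graph.  From now on $G$ is this graph, and
$n=q\ell^d$ is its order.  Let $S_x^+$ and $S_x^-$ be the sums of the creation
and annihilation operators over the vertices at $x$.  Let $S^3_x$ be the number
of particles at $x$, minus $q/2$.  The $q^2$ generators above a bond add up to
\begin{equation}\label{eq:bond}
 L_{xy}=S_x^+S_y^-+S_x^-S_y^+-2\vartheta S^3_xS^3_y+\tfrac12\vartheta q^2 .
\end{equation}

Put $h=\lmax(H)$.  By \cite[Theorem~1.1]{Jiang}, this eigenvalue is attained at
$k=n/2$.  The token graph of a connected graph is connected \cite{FM}, so this
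block has a simple top eigenvalue with a positive unit eigenvector $\psi$.  We
shall see after Lemma~\ref{lem:gd} that no other block attains $h$.

Being unique, $\psi$ is invariant under permutations of the vertices at any one
site.  On the subspace of such vectors, $S^\pm_x$ and $S^3_x$ are spin-$q/2$
operators.  Rotating one sublattice by $\pi$ about the third axis turns $H$
into a constant minus $2\mathcal H$.  Thus $\psi$ is the ground state of
\eqref{eq:xxz} up to single-site isometries, which do not change Schmidt
coefficients.  It suffices to prove both theorems for $\psi$.

Once the qubits are divided into two groups, a vector $\Psi$ becomes a matrix
whose singular values are its Schmidt coefficients.  We write $\|\Psi\|_*$ for
their sum.  The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and
the operator norm of an operator.

A polynomial is \emph{stable} if it does not vanish when all variables have
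positive imaginary part.  We call a polynomial \emph{admissible} if it is
multiaffine and homogeneous, has nonnegative coefficients, and is stable or
zero.  We need four standard facts.

\begin{enumerate}
\item[(P1)] Admissibility is preserved by products in disjoint sets of
variables and by coefficientwise limits.
\item[(P2)] If $p$ is admissible, so is its \emph{contraction}
$(\partial_z+\partial_w)p|_{z=w=0}$ in any two variables $z,w$.
\item[(P3)] If $p(z_1,\ldots,z_m)$ is admissible, so is its \emph{complement}
$z_1\cdots z_m\,p(1/z_1,\ldots,1/z_m)$.
\item[(P4)] If $p\neq0$ is admissible and $i\neq j$, then
$\partial_i\partial_j\log p\leq0$ on the open positive orthant.
\end{enumerate}

The limit statement is Hurwitz's theorem.  Stable polynomials, together with
zero, are closed under identifying variables, differentiating, specializing to
real values, and the inversion $z_i\mapsto-1/z_i$ followed by clearing
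denominators \cite[Lemma~2.4]{Wagner}.  The first three operations give (P2).
The last gives (P3), since by homogeneity the signs form a common factor.
Property (P4) is the Rayleigh inequality
$\partial_ip\,\partial_jp\geq p\,\partial_i\partial_jp$ for multiaffine real
stable polynomials \cite[Theorem~5.6]{Branden}.

Write $z^a=\prod_{i\in a}z_i$.  The symbol of an operator $T$ on qubits is
\begin{equation}\label{eq:symbol}
 \Sym_T(z,w)=\sum_{a,a'}\langle a'|T|a\rangle\,z^{a'}w^{a^c},
\end{equation}
where $a^c$ is the complement of $a$ among the input qubits.  Thus an output
variable marks a particle, and an input variable marks a vacancy.  We call $T$
admissible if its symbol is.  Vectors are included as operators without inputs.
The identity on one qubit has symbol $z+w$ and is admissible.

Joining an output to an input, and summing over the state of the joined wire,
is the contraction (P2) of the two corresponding variables.  Therefore
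\emph{every network formed by joining outputs to inputs of admissible operators
is admissible}.

\section{The local heat gate}

We need the stable form of Jiang's local lemma, because Lorentzian polynomials
need not satisfy (P4).  The same Hessian gives it.

\begin{lemma}[Admissible gates]\label{lem:gate}
Let $-1\leq\vartheta\leq1$, $t\geq0$, and $E'\subseteq E$.  Then
$\exp(t\sum_{e\in E'}L_e)$ is admissible on any set of qubits that contains the
endpoints of $E'$.  The vector $\psi$ is also admissible.
\end{lemma}

\begin{proof}
For $e=\{i,j\}$, the symbol of $e^{tL_e}$ is the quadratic form
\[
 p=z_iz_j+w_iw_j+e^{\vartheta t}\cosh t\,(z_iw_j+z_jw_i)
   +e^{\vartheta t}\sinh t\,(z_iw_i+z_jw_j).
\]
As computed in \cite{Jiang}, its Hessian has eigenvalues
\[
 1+e^{(\vartheta+1)t},\qquad 1-e^{(\vartheta+1)t},\qquad
 -1-e^{(\vartheta-1)t},\qquad e^{(\vartheta-1)t}-1 .
\]
Only the first is positive.  Suppose that $p(\xi+i\xi')=0$ with $\xi$ real and
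$\xi'$ entrywise positive.  Then $p(\xi)=p(\xi')>0$, and $\xi,\xi'$ are
orthogonal for the bilinear form of $p$.  They span a plane on which $p$ is
positive definite, which is impossible.  Hence $e^{tL_e}$ is admissible.

The Lie--Trotter formula expresses $\exp(t\sum_{e\in E'}L_e)$ as a limit of
networks of these gates, so (P1) applies.  Finally, if $|a|=n/2$, then
$|a\rangle$ is admissible and $e^{t(H-h)}|a\rangle$ converges to a positive
multiple of $\psi$ as $t\to\infty$.
\end{proof}

\section{Stable protocols and charge leakage}

A \emph{stable protocol} has two parties, Alice and Bob.  At the start Bob
holds all the qubits, in an admissible vector with particle number $k$.  There
are finitely many moves, each of one of two types.  A party may apply an
admissible number-conserving operator to qubits that it holds.  Or a party may
transfer one qubit to the other.  The operators need not be unitary, and we do
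not renormalize.

Let $\Psi$ be the output.  Let $\Psi_\eps$ be the output obtained when
$I+\eps X$ acts on the transferred qubit during every transfer, where $X$ is
the bit flip.  Let $Q$ be the total particle number minus $k$.  Then $Q\Psi=0$,
but $\Psi_\eps$ can have components of nonzero charge.

\begin{theorem}[Leakage controls entanglement]\label{thm:leak}
Consider a stable protocol with $N$ transfers and output $\Psi\neq0$.  For
$0<\eps<1$, put
\[
 \cM=\max_{\pm}\bigl\|\eps^{\pm2Q}\,\Psi_{2\eps}\bigr\|.
\]
Then, across the final division of the qubits,
\begin{equation}\label{eq:leak}
 \|\Psi\|_*\leq(1+\eps^2)^N\,\frac{\cM^5}{\|\Psi\|^4}.
\end{equation}
\end{theorem}

We will take $\eps$ to be an inverse power of $N$, so that the first factor is
bounded.

To prove the theorem, cut the network at every transfer, and label each cut
wire by a bit.  On a transfer to Alice, the bit is $1$ if the qubit is
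occupied.  On a transfer to Bob, the bit is $1$ if the qubit is vacant.  For a
label string $u\in\{0,1\}^N$, the two halves of the network evaluate to
entrywise nonnegative vectors $\alpha_u$ and $\beta_u$ on the final qubits of
Alice and Bob.  With $\oplus$ denoting addition modulo two,
\begin{equation}\label{eq:decomposition}
 \Psi=\sum_u\alpha_u\otimes\beta_u,
 \qquad
 \Psi_\eps=\sum_{u,v}\eps^{|u\oplus v|}\,\alpha_v\otimes\beta_u .
\end{equation}
If $N'$ transfers go to Bob, then $\alpha_u$ has particle number $|u|-N'$ and
$\beta_u$ has particle number $k+N'-|u|$.  In particular,
\begin{equation}\label{eq:charge}
 Q(\alpha_v\otimes\beta_u)=(|v|-|u|)\,\alpha_v\otimes\beta_u .
\end{equation}

Let $\phi$ stand for either family $\alpha$ or $\beta$.  For
$w,w'\in(0,\infty)^N$, define
\[
 \phi(w)=\sum_u w^u\phi_u,\qquad \cG(w,w')=\ip{\phi(w)}{\phi(w')} .
\]
Since $\Psi\neq0$, the function $\cG$ is strictly positive.  Vectors with
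different particle numbers are orthogonal, so
\begin{equation}\label{eq:scaling}
 \cG(\lambda w,\lambda^{-1}w')=\cG(w,w')\qquad(\lambda>0).
\end{equation}

\begin{lemma}[Gram supermodularity]\label{lem:gram}
Let $g(\xi,\xi')=\log\cG(e^\xi,e^{\xi'})$, with exponentials taken entrywise.
Then $\partial^2g/\partial\xi_i\,\partial\xi'_j\geq0$ for all $i,j$.
\end{lemma}

\begin{proof}
By the choice of labels, the symbols of the networks of Bob and Alice are
\[
 \sum_{u,a}\beta_u(a)\,z^aw^u
 \qquad\text{and}\qquad
 \sum_{u,a}\alpha_u(a)\,z^aw^{u^c}.
\]
Both are admissible.  Multiply the first by its complement, written in new
variables $z',w'$, and contract each $z_i$ with $z'_i$.  By (P1)--(P3), the
resulting polynomial
\[
 \widetilde\cG(w,w')=\sum_{u,v}\ip{\beta_u}{\beta_v}\,w^u(w')^{v^c}
\]
is admissible.  For $\phi=\beta$ we have
$g(\xi,\xi')=\sum_j\xi'_j+\log\widetilde\cG(e^\xi,e^{-\xi'})$, so the claim
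follows from (P4).

The same argument applies to the family $u\mapsto\alpha_{u^c}$.  Returning from
that family to $\alpha$ replaces $(\xi,\xi')$ by $(-\xi,-\xi')$ and adds a
linear function to $g$.  Neither change affects the sign of the mixed
derivatives.
\end{proof}

The next lemma says that one charge moment controls all angles in a box.
Inequalities between vectors are entrywise.

\begin{lemma}[Angles in a box]\label{lem:angle}
Let $w,w'\in(0,\infty)^N$ and $\lambda\geq1$, and define $\Gamma$ by
\begin{equation}\label{eq:gamma}
 e^\Gamma=\frac{\cG(\lambda w,\lambda w')\,
                \cG(\lambda^{-1}w,\lambda^{-1}w')}{\cG(w,w')^2}.
\end{equation}
If $p$ and $p'$ both belong to
$[\lambda^{-1}w,\lambda w]\cap[\lambda^{-1}w',\lambda w']$, then
\[
 \ip{\phi(p)}{\phi(p')}\geq e^{-\Gamma}\,\|\phi(p)\|\,\|\phi(p')\| .
\]
\end{lemma}

\begin{proof}
Put $\xi_\pm=\log(\lambda^{\pm1}w)$ and $\xi'_\pm=\log(\lambda^{\pm1}w')$.  On
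$[\xi_-,\xi_+]\times[\xi'_-,\xi'_+]$, consider
\[
 \Delta(\xi,\xi')=g(\xi,\xi')-g(\xi,\xi'_-)-g(\xi_-,\xi')+g(\xi_-,\xi'_-).
\]
By Lemma~\ref{lem:gram}, this function is nondecreasing in every coordinate.
It vanishes at the lowest corner.  By \eqref{eq:scaling}, it equals $\Gamma$ at
the highest corner.  Hence $0\leq\Delta\leq\Gamma$.

Let $\pi=\log p$ and $\pi'=\log p'$.  The terms of $\Delta$ that depend on only
one argument cancel in the alternating sum, so
\begin{align*}
 g(\pi,\pi)+g(\pi',\pi')-g(\pi,\pi')-g(\pi',\pi)
 &=\Delta(\pi,\pi)+\Delta(\pi',\pi')-\Delta(\pi,\pi')-\Delta(\pi',\pi)\\
 &\leq2\Gamma .
\end{align*}
Since $g$ is symmetric, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leak}]
Set $\lambda=\eps^{-2}$.  For a label string $u$, let $w(u)$ have coordinate
$\eps$ where $u$ is $0$ and coordinate $\eps^{-1}$ where $u$ is $1$.  Define
\begin{align*}
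 \widehat\phi_u&=\sum_v\eps^{|u\oplus v|}\phi_v
   =\eps^{|u|}\,\phi(w(u)),\\
 \phi^\pm_u&=\sum_v\eps^{|u\oplus v|}\lambda^{\pm(|v|-|u|)}\phi_v
   =\eps^{|u|}\lambda^{\mp|u|}\,\phi(\lambda^{\pm1}w(u)).
\end{align*}
Note that $\widehat\phi_u\geq\phi_u\geq0$.

Let $\Gamma_\phi(u,u')$ be the quantity \eqref{eq:gamma} at the base point
$(w(u),w(u'))$, and let $\Gamma_\phi$ be its minimum over $u,u'$.  Every box
$[\lambda^{-1}w(u),\lambda w(u)]$ contains $[\eps,\eps^{-1}]^N$.  We may
therefore apply Lemma~\ref{lem:angle} at a minimizing base point, and obtain
\begin{equation}\label{eq:all-angles}
 \ip{\widehat\phi_v}{\widehat\phi_{v'}}
 \geq e^{-\Gamma_\phi}\|\widehat\phi_v\|\,\|\widehat\phi_{v'}\|
 \qquad\text{for all }v,v'.
\end{equation}

We bound $\Gamma_\alpha$ by averaging over base points.  For every $u,u'$, the
definition \eqref{eq:gamma} gives
\[
 e^{\Gamma_\alpha/2}\ip{\alpha_u}{\alpha_{u'}}
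 \leq e^{\Gamma_\alpha(u,u')/2}\ip{\widehat\alpha_u}{\widehat\alpha_{u'}}
 =\ip{\alpha^+_u}{\alpha^+_{u'}}^{1/2}\ip{\alpha^-_u}{\alpha^-_{u'}}^{1/2}.
\]
Multiply by $\ip{\beta_u}{\beta_{u'}}\geq0$, sum over $u,u'$, and apply the
Cauchy--Schwarz inequality.  Using \eqref{eq:decomposition} and
\eqref{eq:charge}, we get
\[
 e^{\Gamma_\alpha/2}\|\Psi\|^2
 \leq\Bigl\|\sum_u\alpha_u^+\otimes\beta_u\Bigr\|\,
     \Bigl\|\sum_u\alpha_u^-\otimes\beta_u\Bigr\|
 =\|\lambda^{Q}\Psi_\eps\|\,\|\lambda^{-Q}\Psi_\eps\|
 \leq\cM^2 .
\]
The last step holds because $0\leq\Psi_\eps\leq\Psi_{2\eps}$.  Exchanging the
roles of the parties gives the same bound for $\Gamma_\beta$, since
$\sum_u\alpha_u\otimes\beta^\pm_u=\lambda^{\mp Q}\Psi_\eps$.  Thus
\begin{equation}\label{eq:gamma-bound}
 e^{(\Gamma_\alpha+\Gamma_\beta)/2}\leq\cM^4/\|\Psi\|^4 .
\end{equation}

By the triangle inequality for $\|\cdot\|_*$ and by \eqref{eq:all-angles},
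\begin{equation}\label{eq:nuclear}
 \|\Psi\|_*^2
 \leq\Bigl(\sum_u\|\widehat\alpha_u\|\,\|\widehat\beta_u\|\Bigr)^2
 \leq e^{\Gamma_\alpha+\Gamma_\beta}
      \Bigl\|\sum_u\widehat\alpha_u\otimes\widehat\beta_u\Bigr\|^2 .
\end{equation}
The last vector is the output when $(I+\eps X)^2$ acts during each transfer.
Entrywise, $(I+\eps X)^2\leq(1+\eps^2)(I+2\eps X)$.  The norm of that vector is
therefore at most $(1+\eps^2)^N\|\Psi_{2\eps}\|$.  Finally,
\[
 \|\Psi_{2\eps}\|^2=\ip{\lambda^Q\Psi_{2\eps}}{\lambda^{-Q}\Psi_{2\eps}}
 \leq\cM^2 .
\]
Inserting these bounds and \eqref{eq:gamma-bound} into \eqref{eq:nuclear}
proves \eqref{eq:leak}.
\end{proof}

\section{Gaussian domination}

The leakage estimate needs a quadratic bound on the response of $h$ to a field.
The following form of Gaussian domination \cite{DLS,KLS} allows an arbitrary
function on the bonds.  We include its proof.

\begin{lemma}[Quadratic response]\label{lem:gd}
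Let $\vartheta>0$.  For all real numbers $\gamma_{xy}$ indexed by the bonds,
\begin{equation}\label{eq:gd}
 \lmax\Bigl(H+\sum_{xy}\gamma_{xy}(S^3_x+S^3_y)\Bigr)
 \leq h+\frac1{4\vartheta}\sum_{xy}\gamma_{xy}^2 .
\end{equation}
\end{lemma}

\begin{proof}
For a real function $b$ on the bonds, put
\[
 H(b)=H+\sum_{xy}\bigl(2\vartheta b_{xy}(S^3_x+S^3_y)-\vartheta b_{xy}^2\bigr),
 \qquad h(b)=\lmax(H(b)).
\]
It suffices to prove $h(b)\leq h(0)$ and then take $b=\gamma/(2\vartheta)$.
The diagonal part of the bond term in $H(b)$ is, up to a fixed constant,
\[
 -\vartheta(S^3_x+S^3_y-b_{xy})^2+\vartheta(S^3_x)^2+\vartheta(S^3_y)^2 .
\]

Cut the torus into two halves by a pair of planes that bisect bonds.  Identify
the right half with the left by reflection, and exchange particles with
vacancies on the right.  Then $H(b)$ takes the form
\[
 B\otimes I+I\otimes B'+\sum_\nu C_\nu\otimes C'_\nu ,
\]
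where all matrices are real and $B,B'$ are symmetric.  A crossing bond $xy$,
with $x$ on the left, contributes the three pairs
\[
 (C_\nu,C'_\nu)=(S_x^+,S_x^+),\quad(S_x^-,S_x^-),\quad
 \bigl(\sqrt{2\vartheta}\,(S^3_x-b_{xy}),\ \sqrt{2\vartheta}\,S^3_x\bigr).
\]
Its remaining terms are placed in $B$ and $B'$, with
$-\vartheta(S^3_x-b_{xy})^2$ in $B$ and the fixed constant divided equally.

Replacing the primed matrices by the unprimed ones gives $H(b^{\mathrm L})$.
Here $b^{\mathrm L}$ equals $b$ on the left, equals minus its reflection on the
right, and vanishes on the crossing bonds.  The opposite replacement gives
$H(b^{\mathrm R})$, where $b^{\mathrm R}$ is defined in the same way from the
right half.

Write a real unit top eigenvector of $H(b)$ as a matrix with singular value
decomposition $c=U\Sigma W^{\mathsf T}$.  Put
$c_{\mathrm L}=U\Sigma U^{\mathsf T}$ and $c_{\mathrm R}=W\Sigma W^{\mathsf T}$.
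The expectations of $B\otimes I$ and $I\otimes B'$ in $c$ are
$\Tr(c_{\mathrm L}^2B)$ and $\Tr(c_{\mathrm R}^2B')$.  The expectation of
$C_\nu\otimes C_\nu'$ is the Hilbert--Schmidt inner product of
$\Sigma^{1/2}U^{\mathsf T}C_\nu U\Sigma^{1/2}$ and
$\Sigma^{1/2}W^{\mathsf T}C'_\nu W\Sigma^{1/2}$.  It is therefore at most
\[
 \tfrac12\Tr(c_{\mathrm L}C_\nu c_{\mathrm L}C_\nu^{\mathsf T})
 +\tfrac12\Tr(c_{\mathrm R}C'_\nu c_{\mathrm R}{C'_\nu}^{\mathsf T}).
\]
Using $c_{\mathrm L}$ and $c_{\mathrm R}$ as trial vectors gives
$h(b)\leq\frac12h(b^{\mathrm L})+\frac12h(b^{\mathrm R})$.

Now consider the finitely many bond functions whose values lie in
$\{0\}\cup\{\pm b_{xy}\}$.  Among those that maximize $h(\cdot)$, choose one
with the smallest support.  If its support contains a bond, cut through that
bond.  Both reflected functions are then maximizers, and one of them has
smaller support.  Hence the zero function is a maximizer.
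\end{proof}

If $k\neq n/2$, take $\gamma$ to be a small constant with the sign of $k-n/2$.
Then \eqref{eq:gd} gives $\lmax(H_k^{(\vartheta)})<h$.  This confirms the
uniqueness of the ground state.

\section{The global heat flow as a protocol}

Fix $R$ and $\eta$.  Below, $C$ and the constants implicit in $O(\cdot)$ depend
only on $d,q,\vartheta$.  Let $K=\lceil C_0|R|/\eta\rceil$, where $C_0$ is
sufficiently large in terms of these constants.  Set
\begin{equation}\label{eq:parameters}
 \delta=K^{-4},\qquad \eps=K^{-8},\qquad s=2\log(1/\eps),\qquad
 r_0=\lceil5s\rceil,\qquad J=\lceil\log_2|R|\rceil .
\end{equation}
Then $20\leq r_0\leq K$.  Put $r_i=2^ir_0$.

We first construct a moving region for Alice.  For $f:\Lambda\to\R$, let
$\nabla f$ be the function on bonds with values $f(x+e_\nu)-f(x)$.  Thus
$\|\nabla\one_R\|_1=|\partial R|\geq1$.  For $0\leq i\leq J$, let $f_i$ be the
average of the translates of $\one_R$ by the vectors in
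$\{0,\ldots,r_i-1\}^d$.  These translates are allowed to wrap around the torus.
We have $0\leq f_i\leq1$ and
\begin{equation}\label{eq:averages}
 \|f_i\|_1=|R|,\qquad
 \|\nabla f_i\|_\infty\leq\frac1{r_i},\qquad
 \|\nabla f_i\|_1\leq|\partial R|,\qquad
 \|f_i-\one_R\|_1\leq r_i|\partial R| .
\end{equation}
The second bound follows by telescoping along one coordinate.  The third holds
because averaging commutes with $\nabla$.  The last follows by writing a
translation as a sequence of unit steps.

Put $f_{J+1}=0$.  For $i=0,\ldots,J$ in turn, interpolate linearly from $f_i$
to $f_{i+1}$ in $r_i/\delta$ equal steps.  This produces a sequence
$m_0=f_0,m_1,\ldots,m_M=0$ of functions with values in $[0,1]$.  Since
$\sum_{i\leq J}r_i\leq4|R|r_0\leq K^2$, we have $M\leq K^6$.  Moreover,
\begin{equation}\label{eq:profile}
 \|m_j\|_1\leq|R|,\qquad
 \|\nabla m_j\|_\infty\leq\frac1{r_0},\qquad
 \|m_j-m_{j+1}\|_\infty\leq\frac\delta{r_0}.
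\end{equation}

\begin{lemma}[Dirichlet energy]\label{lem:energy}
Let
$\mathcal E_j=\delta\|\nabla m_j\|_2^2+\delta^{-1}\|m_j-m_{j+1}\|_2^2$.  Then
\[
 \sum_{j<M}\mathcal E_j\leq4(J+1)|\partial R| .
\]
\end{lemma}

\begin{proof}
During stage $i$, equation \eqref{eq:averages} gives
$\|\nabla m_j\|_2^2\leq\|\nabla m_j\|_\infty\|\nabla m_j\|_1
\leq|\partial R|/r_i$.  The first terms of $\mathcal E_j$ therefore add up to
at most $|\partial R|$ over that stage.  The second terms add up to
\[
 \|f_i-f_{i+1}\|_2^2/r_i\leq\|f_i-f_{i+1}\|_1/r_i .
\]
For $i<J$ this is at most $3|\partial R|$.  For $i=J$ it is at most
$|R|/r_J\leq1$.
\end{proof}

Define $\Omega_j=\{x:m_j(x)>1/2\}$.  Then $\Omega_M=\varnothing$, and
\begin{equation}\label{eq:regions}
 |\Omega_j|\leq2|R|,\qquad
 |\Omega_0\mathbin\triangle R|\leq2r_0|\partial R| .
\end{equation}
Put $\bar H=H-hI$ and
\begin{equation}\label{eq:steps}
 V_j=\sum_{xy\in\partial\Omega_j}L_{xy},\qquad
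 T_j=e^{\delta(\bar H-V_j)}e^{\delta V_j},\qquad
 \Psi=T_0T_1\cdots T_{M-1}\psi .
\end{equation}

The vector $\Psi$ is the output of the following stable protocol.  Bob starts
with $\psi$, and the steps are performed in the order $j=M-1,\ldots,0$.  Before
step $j$, Alice holds the sites of $\Omega_{j+1}$.  Let $\Omega_j^\circ$ be the
set of sites of $\Omega_j$ that have no neighbor outside $\Omega_j$.
\begin{enumerate}
\item The parties transfer the qubits at the sites of
$\Omega_{j+1}\mathbin\triangle\Omega_j^\circ$.  Alice now holds
$\Omega_j^\circ$.
\item Bob holds both ends of every bond in $\partial\Omega_j$, and he applies
$e^{\delta V_j}$.
\item Bob sends the qubits at the sites of $\Omega_j\setminus\Omega_j^\circ$ to
Alice.
\item No term of $H-V_j$ joins the two parties, so $e^{\delta(\bar H-V_j)}$ is
a tensor product.  Each party applies one factor.
\end{enumerate}
Lemma~\ref{lem:gate} shows that the initial vector and all these operators are
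admissible.  At the end Alice holds $\Omega_0$.  Each step uses at most $6q|R|$
transfers, so $N\leq K^7$ and $(1+\eps^2)^N\leq2$.

Suppose that $x$ is transferred in step $j$ or is an endpoint of a bond in
$\partial\Omega_j$.  Then either $x\in\Omega_j\mathbin\triangle\Omega_{j+1}$,
or $x$ has a neighbor on the other side of $\partial\Omega_j$.  In both cases
\eqref{eq:profile} gives
\begin{equation}\label{eq:near-level}
 |m_j(x)-\tfrac12|\leq1/r_0 .
\end{equation}

The splitting error must be bounded independently of the volume.  For a matrix
$P$, let $\omega(P)=\lmax(\frac12(P+P^*))$, so that
$\|e^{tP}\|\leq e^{t\omega(P)}$ for $t\geq0$.  The identities
\[
 e^{\delta P}e^{\delta Y}-e^{\delta(P+Y)}
 =\int_0^\delta e^{(\delta-t)(P+Y)}[e^{tP},Y]e^{tY}\,dt,
 \qquad
 [e^{tP},Y]=\int_0^te^{(t-t')P}[P,Y]e^{t'P}\,dt'
\]
imply
\begin{equation}\label{eq:trotter}
 \bigl\|e^{\delta P}e^{\delta Y}-e^{\delta(P+Y)}\bigr\|
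 \leq\tfrac12\delta^2\,\|[P,Y]\|\,e^{\delta(\omega(P)+\|Y\|)} .
\end{equation}

\begin{lemma}[Accuracy]\label{lem:accuracy}
We have $\|\Psi-\psi\|\leq1/K$.
\end{lemma}

\begin{proof}
The operator $V_j$ is a sum of $O(|R|)$ bond terms, and each of them commutes
with all but $O(1)$ bond terms of $H$.  Hence $\|V_j\|$ and
$\|[\bar H-V_j,V_j]\|$ are $O(|R|)$.  Since $\omega(\bar H)=0$, we also have
$\omega(\bar H-V_j)\leq\|V_j\|$.  By \eqref{eq:trotter},
\[
 \|T_j-e^{\delta\bar H}\|\leq C\delta^2|R| .
\]
The operator $e^{\delta\bar H}$ has norm one and fixes $\psi$.  Telescoping
gives $\|\Psi-\psi\|\leq(1+C\delta^2|R|)^M-1$.  This is at most $1/K$, because
$M\delta^2\leq K^{-2}$ and $|R|\leq K/C_0$.
\end{proof}

\section{The leakage estimate and the area law}

For the protocol just described, $Q=\sum_xS^3_x$ and
$\eps^{\mp2Q}=e^{\pm sQ}$.

\begin{lemma}[Leakage]\label{lem:leakage}
For $\sigma=\pm1$,
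\[
 \log\bigl\|e^{\sigma sQ}\Psi_{2\eps}\bigr\|\leq Cs^2(J+1)|\partial R| .
\]
\end{lemma}

\begin{proof}
We spread the rotation $e^{\sigma sQ}$ over space and time, in such a way that
it vanishes wherever the noise acts.

Let $\chi:[0,1]\to[0,1]$ equal $1$ on $[\frac25,\frac35]$, vanish outside
$(\frac15,\frac45)$, and be linear on the two remaining intervals.  It is
$5$-Lipschitz.  Define
\[
 F_j(x)=\tfrac12\chi(m_j(x))+\tfrac12\chi(m_j(x-e_1)),
 \qquad \theta_j=\sigma s(1-F_j).
\]
By \eqref{eq:profile}, the support of $F_j$ has at most $10|R|$ sites, and
$\|\nabla\theta_j\|_\infty\leq5s/r_0\leq1$.  Since $2/r_0\leq1/10$, we also
have $\theta_j(x)=0$ at every site that satisfies \eqref{eq:near-level}.

For $\theta:\Lambda\to\R$, write
$\mathcal D(\theta)=\exp(\sum_x\theta(x)S^3_x)$.  The noisy version of step $j$
is
\[
 \widetilde T_j=e^{\delta(\bar H-V_j)}\,E_j\,e^{\delta V_j}\,E'_j ,
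\]
where $E_j$ and $E'_j$ are products of $I+2\eps X$ over the transferred qubits.
Both are within $O(\eps|R|)$ of the identity.  By the preceding paragraph,
$\mathcal D(\theta_j)$ commutes with $E_j$, $E_j'$, and $V_j$.

Since $F_M=0$ and $Q\psi=0$, we have $\mathcal D(\theta_M)\psi=\psi$.  Hence
\begin{equation}\label{eq:telescoping}
 e^{\sigma sQ}\Psi_{2\eps}
 =\mathcal D(\sigma sF_0)\,Z_0Z_1\cdots Z_{M-1}\psi,
 \qquad
 Z_j=\mathcal D(\theta_j)\,\widetilde T_j\,\mathcal D(-\theta_{j+1}).
\end{equation}
Put $P_j=\mathcal D(\theta_j)\bar H\mathcal D(-\theta_j)$ and
$Y_j=\delta^{-1}\sum_x(\theta_j(x)-\theta_{j+1}(x))S^3_x$.  Then
\begin{equation}\label{eq:Z}
 Z_j=e^{\delta(P_j-V_j)}\,E_j\,e^{\delta V_j}\,E'_j\,e^{\delta Y_j}.
\end{equation}

The two-site average in the definition of $F_j$ puts $Y_j$ in the form required
by Lemma~\ref{lem:gd}:
\[
 Y_j=\sum_x\gamma_x(S^3_x+S^3_{x+e_1}),\qquad
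 \gamma_x=\frac{\sigma s}{2\delta}\bigl(\chi(m_{j+1}(x))-\chi(m_j(x))\bigr).
\]
Here $|\gamma_x|\leq1$, and at most $10|R|$ of the $\gamma_x$ are nonzero.

Conjugation by $\mathcal D(\theta_j)$ multiplies $S_x^+S_y^-$ by
$e^{\theta_j(x)-\theta_j(y)}$.  Thus $P_j$ is a scalar plus a sum of bounded
bond terms, and it differs from $\bar H$ on only $O(|R|)$ bonds.  It follows
that $\omega(P_j)\leq C|R|$.  The norms of $V_j$, $Y_j$, $[P_j-V_j,V_j]$, and
$[P_j,Y_j]$ are also $O(|R|)$.  Every factor in \eqref{eq:Z} therefore has
bounded norm.  Removing $E_j$ and $E_j'$, and then applying \eqref{eq:trotter}
twice, gives
\begin{equation}\label{eq:Z-norm}
 \|Z_j\|\leq e^{\delta\,\omega(P_j+Y_j)}+C(\eps+\delta^2)|R| .
\end{equation}

The Hermitian part of $P_j+Y_j$ is
\[
 \bar H+Y_j+\sum_{xy}\bigl(\cosh(\theta_j(x)-\theta_j(y))-1\bigr)
 (S_x^+S_y^-+S_x^-S_y^+).
\]
Apply Lemma~\ref{lem:gd} to the first two terms.  For the sum, use
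$\cosh t-1\leq t^2$ when $|t|\leq1$.  This yields
\[
 \delta\,\omega(P_j+Y_j)
 \leq\frac{\delta}{4\vartheta}\sum_x\gamma_x^2
      +q^2\delta\,\|\nabla\theta_j\|_2^2
 \leq Cs^2\mathcal E_j .
\]
Together with \eqref{eq:Z-norm}, we obtain
$\log\|Z_j\|\leq Cs^2\mathcal E_j+C(\eps+\delta^2)|R|$.  Now
$M(\eps+\delta^2)\leq2K^{-2}$, so Lemma~\ref{lem:energy} gives
\[
 \sum_{j<M}\log\|Z_j\|\leq Cs^2(J+1)|\partial R| .
\]

It remains to bound the first factor in \eqref{eq:telescoping}.  If
$\chi(m_0(x))\neq0$, then $|f_0(x)-\one_R(x)|>1/5$.  Hence
$\|F_0\|_1\leq5r_0|\partial R|$ by \eqref{eq:averages}, and
\[
 \log\|\mathcal D(\sigma sF_0)\|\leq\tfrac12qs\|F_0\|_1\leq Cs^2|\partial R| .
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Lemma~\ref{lem:accuracy} gives $\|\Psi\|\geq1/2$.  By Theorem~\ref{thm:leak}
and Lemma~\ref{lem:leakage},
\[
 \log\|\Psi\|_*\leq Cs^2(J+1)|\partial R|
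\]
across the cut $(\Omega_0,\Lambda\setminus\Omega_0)$.  The $i$th largest
Schmidt coefficient of $\Psi$ is at most $\|\Psi\|_*/i$.  Keeping the largest
$\lceil K^2\|\Psi\|_*^2\rceil$ of them therefore changes $\Psi$ by at most
$1/K$.  The truncated vector is within $2/K\leq\eta$ of $\psi$.

Moving one qubit across a cut at most doubles the Schmidt rank.  By
\eqref{eq:regions}, passing from $\Omega_0$ to $R$ multiplies the rank by at
most $2^{2qr_0|\partial R|}$.  Finally, $s$, $r_0$, and $\log K$ are all
$O(\log(2|R|/\eta))$, while $J+1=O(\log(2|R|))$.  This proves \eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Apply Theorem~\ref{thm:rank} with $\eta=1/(2|R|)$, and let $D$ be the rank of
the approximating vector.  Let $p_1\geq p_2\geq\cdots$ be the squared Schmidt
coefficients of $\psi$ across $R$.  At most $2^{q|R|}$ of them are nonzero.  By
the Eckart--Young theorem, $\sum_{i>D}p_i\leq\eta^2$.  Splitting the entropy
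according to whether $i\leq D$ gives
\[
 \Ent(R)\leq\log2+\log D+\eta^2q|R|\log2\leq C|\partial R|\log^3(2|R|).
 \qedhere
\]
\end{proof}

\section{Matrix product states and infinite volume}

Because Theorem~\ref{thm:rank} applies to every cut, it gives a compressed
description of the whole ground state.

\begin{corollary}\label{cor:mps}
Order the sites of $\Lambda$ lexicographically, and let $0<\eta\leq1/2$.  For
$0<\vartheta\leq1$, the ground state of \eqref{eq:xxz} is within distance
$\eta$ of a matrix product state of bond dimension
\[
 \exp\bigl(C\,\ell^{d-1}\log\ell\,\log^2(\ell/\eta)\bigr).
\]
\end{corollary}

\begin{proof}
An initial segment $R$ meets each coordinate line in an interval, so
$|\partial R|\leq2d\ell^{d-1}$.  Apply Theorem~\ref{thm:rank} to each initial
segment with accuracy $\eta/(2\ell^d)$.  By \cite[Lemma~1]{VC}, there is a
matrix product state of bond dimension $D$ whose squared error is at most twice
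the sum, over all these cuts, of the squared Schmidt coefficients beyond the
$D$th.  With $D$ equal to the largest of the resulting ranks, the squared error
is at most $\eta^2$.
\end{proof}

On the square lattice with $n$ spins, the ground state can thus be specified to
inverse-polynomial accuracy by $\exp(O(\sqrt n\log^3n))$ numbers.

\begin{corollary}\label{cor:infinite}
Let $0<\vartheta\leq1$, and take any weak-$*$ limit point of the torus ground
states as $\ell\to\infty$.  In this state, every finite nonempty
$R\subset\Z^d$ has entropy at most $C|\partial R|\log^3(2|R|)$.
\end{corollary}

\begin{proof}
For large $\ell$, the set $R$ embeds in the torus with the same boundary.  The
bound \eqref{eq:area} does not depend on $\ell$, and entropy is continuous on
the density matrices of $R$.
\end{proof}

\begin{remark}[The parameter range]
The condition $\vartheta\leq1$ is used only in Lemma~\ref{lem:gate}.  The
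condition $\vartheta>0$ is used only in Lemma~\ref{lem:gd}.
Theorem~\ref{thm:leak} itself applies throughout $[-1,1]$, on any graph and at
any particle number.  Some input such as Lemma~\ref{lem:gd} is needed to bound
the leakage.  Indeed, paths with rapidly decaying edge weights can have
volume-law entanglement at $\vartheta=0$ \cite{VRL}, although their gates are
admissible.
\end{remark}

The theorems leave open the case $\vartheta\leq0$, fillings other than one
half, and the removal of the logarithms for $d\geq2$.  They also do not provide
a projected entangled pair state of small bond dimension, which is a stronger
requirement than low Schmidt rank across each cut.

\end{document}
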